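\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{notn}[equation]{Notation}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}

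\begin{document}

\title[Maximal monodromy of quantum $\cD$-modules]{Quantum $\cD$-modules of
Calabi--Yau threefolds in Fano manifolds have maximal monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a smooth anticanonical divisor in an arbitrary Fano fourfold. We prove
that the monodromy group of the quantum $\cD$-module of $Z$ is Zariski dense in
$\Sp(2b_2(Z)+2,\C)$. It follows that the quantum differential equations of $Z$ are
exactly the equations of one power series, the regularized quantum period of the
fourfold. It also follows that the curve classes with a nonzero genus zero
Gromov--Witten invariant are Zariski dense in $H_2(Z,\C)$, and that infinitely many
instanton numbers are nonzero. The proof needs neither a mirror family nor a formula
for the invariants. It rests on an inequality for rational curves through two
general points.
\end{abstract}

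\subjclass{14N35, 14J32, 14J45, 14D05}
\keywords{Quantum differential modules, Gromov--Witten invariants, Calabi--Yau
threefolds, monodromy, free rational curves}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the genus zero Gromov--Witten invariants of a
Calabi--Yau threefold are governed by a Picard--Fuchs system. For complete
intersections in toric varieties this is a theorem of Givental \cite{Giv98} and
Lian--Liu--Yau \cite{LLY}. Mann and Mignon \cite{MM} then determined the ideal of
all the quantum differential equations: it is a left quotient of a GKZ ideal. This
answered a question of Cox and Katz \cite{CK}.

These results start from a hypergeometric formula, which is not available in
general. The usual practice, going back to Batyrev and van Straten \cite{BvS}, is to
compute a single power series, to look for the operators that annihilate it, and to
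read the invariants from the other solutions. This presupposes that one solution
determines the whole system. A more basic question is whether the system differs
from its classical limit at all, that is, whether some invariant is nonzero.

Both questions are controlled by the monodromy group. For the hypergeometric
equations in one variable, its Zariski closure was found by Beukers and Heckman
\cite{BH}. Other explicit families are treated, for example, by Goto--Koike
\cite{GK} and Sheng--Xu--Zuo \cite{SXZ}. These proofs use an explicit equation or
the vanishing cycles of a given family.

In this paper the ambient space is arbitrary. Let $X$ be a smooth complex Fano
fourfold and let $Z\in|-K_X|$ be smooth. Every Calabi--Yau threefold that is a
general complete intersection of ample and globally generated divisors in a
projective manifold arises in this way: omit one of the equations. This includes
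all the Calabi--Yau threefolds covered by the main theorem of \cite{MM}.

Put $h=b_2(X)=b_2(Z)$ and let $\bT\simeq(\C^*)^h$ be the torus of Novikov
parameters. The quantum Lefschetz theorem provides a multivalued function $\Pi$,
defined near the large radius limit of $\bT$, with values in $H^{2*}(Z)$. Up to the
mirror map, its components form a basis of solutions of the quantum $\cD$-module of
$Z$. Its component of degree zero is the regularized quantum period of $X$,
\[
 \varpi(q)=1+\sum_{|\beta|\ge2}|\beta|!\,
 \langle\pt\,\psi^{|\beta|-2}\rangle^X_{0,1,\beta}\;q^\beta,
 \qquad |\beta|:=c_1(X)\cdot\beta .
\]

\begin{thm}[See Theorem \ref{thm:main}]\label{thm:intro1}
The function $\Pi$ continues analytically along every path in the complement of the
hypersurface $\det(1-c_1(X)\bullet_q)=0$ of $\bT$. Its monodromy group is a Zariski
dense subgroup of $\Sp(H^{2*}(Z))\simeq\Sp(2h+2,\C)$.
\end{thm}

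In particular, an algebraic differential operator annihilates $\Pi$ if and only if
it annihilates $\varpi$ (Corollary \ref{cor:ideal}). This describes the quantum
differential ideal without any toric hypothesis. It also shows that an identity
between $\varpi$ and one period of a mirror family, of the kind proved by Mandel
\cite{Man} and Johnston \cite{Joh}, extends to all the solutions.

Denote by $N_\beta$ the genus zero Gromov--Witten invariants of $Z$, and by
\[
 F(\tau)=\frac16\int_Z\tau^3+\sum_{\beta\ne0}N_\beta\,e^{\tau\cdot\beta},
 \qquad\tau\in H^2(Z),
\]
its prepotential. The instanton numbers $n_\beta$ are defined by
$N_\beta=\sum_{k\mid\beta}k^{-3}n_{\beta/k}$.

\begin{thm}[See \S\ref{sub:GW}]\label{thm:intro2}
For every $Z$ as above, the following holds.
\begin{enumerate}
\item The classes $\beta$ with $N_\beta\neq0$ are Zariski dense in $H_2(Z,\C)$.
\item Infinitely many instanton numbers $n_\beta$ are nonzero.
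\item The field generated over $\C$ by the coordinates of $\tau$, by $F$ and by all
its partial derivatives has transcendence degree $2h^2+6h+3$.
\end{enumerate}
\end{thm}

For $h=1$, point (3) shows that the Yukawa coupling $F'''$ satisfies no algebraic
differential equation of order less than seven. For the quintic this is due to
Zudilin \cite{Zud}.

The proof of Theorem \ref{thm:intro1} has three steps.
\begin{enumerate}
\item We identify the components of $\Pi$ with the solutions of an explicit
symplectic connection on $H^{2*}(X)/H^4(X)$. This is a form of Dubrovin's second
structure connection \cite{Dub}. Its relation with anticanonical sections is due to
Golyshev \cite{Gol} and Iritani--Mann--Mignon \cite{IMM}.
\item Let $\sigma(t)$ be the solution of the quantum differential equation of $X$
attached to the class of a point. We prove that its Poincar\'e square is at least
$\varepsilon\|\sigma(t)\|^2$ for large $t$ (Theorem \ref{thm:pos}). This is the
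main point. The square counts rational curves through two general points, and we
bound this count from below by gluing free curves.
\item The inequality produces a singular point of $\varpi$ whose monodromy acts on
$\varpi$, to leading order, like a Picard--Lefschetz transformation. Here we use
the exponential type theorem of Pomerleano--Seidel \cite{PS} and Chen \cite{Che}.
We conclude with a computation on transvections, in the manner of Kazhdan and
Margulis (see \cite[\S5]{Del}).
\end{enumerate}

The interpretation of $\varpi$ by free curves is due to Mandel \cite{Man}, and the
role of its dominant singularity is studied in \cite{GHIKLS}. Invariants with point
insertions are central to the work on Koll\'ar's conjecture on symplectic rational
connectedness, see \cite{Tia,PD}. We believe that estimates close to the first
inequality of Lemma \ref{lem:glue} also underlie the proof of the generalized Mukai
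conjecture \cite{OAI}, and we claim no priority for that inequality.

We do not treat Calabi--Yau manifolds of higher dimension (see Remark
\ref{rem:dim}). Nor do we prove that the monodromy preserves a lattice.

Sections \ref{sec:conn}, \ref{sec:pos} and \ref{sec:mono} carry out the three steps.
Section \ref{sec:appl} contains the applications, and Section \ref{sec:ex} gives two
examples.

\begin{notn}
Cohomology has complex coefficients unless stated otherwise, and curve classes are
taken modulo torsion. The letters $C$ and $\varepsilon$ in estimates denote positive
constants, which may change from line to line.
\end{notn}

\section{The quantum $\cD$-module of an anticanonical threefold}\label{sec:conn}

\subsection{Quantum product and periods}

\begin{notn}
Put $H=H^{2*}(X)$ and $c=c_1(X)$. A class in $H^{2j}(X)$ has \emph{degree} $j$, and
a curve of class $\beta$ has \emph{degree} $|\beta|=c\cdot\beta$. We write
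$(\cdot,\cdot)$ for the Poincar\'e pairing, and $(\phi_i)$, $(\phi^i)$ for dual
bases of $H$. Let $\mu$ be the multiplication by $j-2$ on $H^{2j}(X)$. It is skew
for the Poincar\'e pairing.

Put $\bT=\Hom(H_2(X,\Z),\C^*)$. For $q\in\bT$ we choose $\rho\in H^2(X)$ with
$q^\beta=e^{\rho\cdot\beta}$, and $e^\rho$ denotes the exponential of $\rho$ in
cohomology. For $D\in H^2(X)$, let $\partial_D$ be the derivative in the direction
$D$, so that $\partial_Dq^\beta=(D\cdot\beta)q^\beta$. Put $\theta=\partial_c$.
\end{notn}

Let $\iota:Z\to X$ be the inclusion and put $A=H^{2*}(Z)$. By the Lefschetz
theorems, $\iota$ identifies $H^2$ and $H_2$ of $X$ with those of $Z$, and the ring
$A$ is generated by $H^2(Z)$. Hence $\iota^*:H\to A$ is surjective, the classes
$e^D$ span $A$, and
\[
 \dim A=2h+2=\dim H-\dim H^4(X).
\]
We endow $A$ with the symplectic form $\langle a,b\rangle=\int_Za^\vee b$, where
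$a^\vee=(-1)^ja$ for $a\in H^{2j}(Z)$.

The small quantum product $\bullet=\sum_\beta q^\beta\bullet_\beta$ of $X$ is
polynomial in $q$. Define endomorphisms of $H$ by $\cJ_0=\mathrm{id}$ and
\[
 \cJ_\beta\alpha=\sum_i\Big\langle\alpha,\frac{\phi_i}{1-\psi}
 \Big\rangle_{0,2,\beta}\phi^i\qquad(\beta\neq0).
\]
The quantum differential equation \cite[Chapter 10]{CK} reads
\begin{equation}\label{eq:QDE}
 (D+D\cdot\beta)\,\cJ_\beta\alpha
 =\sum_{\beta'}\cJ_{\beta-\beta'}(D\bullet_{\beta'}\alpha).
\end{equation}
Put $G_\beta=(\pt,\cJ_\beta1)$. Thus $G_0=1$, $G_\beta=0$ if $|\beta|=1$, and
$G_\beta=\langle\pt\,\psi^{|\beta|-2}\rangle_{0,1,\beta}$ otherwise.

\begin{defn}
We put
\[
 \Pi(q)=\iota^*\Big(e^\rho\sum_\beta q^\beta\,(c+1)\cdots(c+|\beta|)\,
 \cJ_\beta1\Big).
\]
A \emph{period} is a function $\varphi(\Pi)$ with $\varphi\in A^*$. The component
of $\Pi$ in $H^0(Z)$ is the period $\varpi=\sum_\beta|\beta|!\,G_\beta q^\beta$.
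\end{defn}

Since the leading terms $e^\rho$ span $A$, the space of periods has dimension
$2h+2$. The quantum Lefschetz theorem \cite{Lee,CG} states that $\Pi/\varpi$ is the
$J$-function of $Z$ at a point $\tau=\rho+O(q)$, called the mirror map. For a
Calabi--Yau threefold this means that
\begin{equation}\label{eq:mirror}
 \Pi=\varpi\cdot\big(1,\ \tau,\ \nabla F(\tau),\ \tau\cdot\nabla F(\tau)-2F(\tau)\big)
 \in H^0\oplus H^2\oplus H^4\oplus H^6 .
\end{equation}
In particular $\langle\Pi,\partial_D\Pi\rangle=0$.

\subsection{An explicit connection}

Let $\bT^\circ\subset\bT$ be the open set on which $1-c\,\bullet$ is invertible. On
$\bT^\circ$, consider the following system for an $H$-valued function $Y$:
\begin{equation}\label{eq:sys}
 \partial_DY=D\bullet(1-c\,\bullet)^{-1}\mu Y,\qquad D\in H^2(X).
\end{equation}
The constants in $H^4(X)=\ker\mu$ are solutions. Denote by $\mathcal S$ the space of
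local solutions modulo these constants.

\begin{prop}\label{prop:sys}
\begin{enumerate}
\item The system \eqref{eq:sys} is integrable, and
$\Omega(Y_1,Y_2)=(\mu Y_1,Y_2)$ is a constant symplectic form on $\mathcal S$.
\item The series $\Pi$ converges near the large radius limit, and
$Y\mapsto(1-c,Y)$ is an isomorphism from $\mathcal S$ to the space of periods.
\end{enumerate}
\end{prop}

\begin{proof}
For $k\in\Z$, the function $\Gamma(c+k+2)/\Gamma(c)$ is holomorphic at $c=0$. Its
Taylor series defines a class $g_k\in H$, and $g_k=(c+k+1)g_{k-1}$. For
$\gamma\in H$, define $Y_\gamma$ by
\begin{equation}\label{eq:Ygamma}
 (\alpha,Y_\gamma)=\Big(\gamma,\ e^\rho\sum_\beta q^\beta\,g_{|\beta|-j}\,
 \cJ_\beta\alpha\Big),\qquad\alpha\in H^{2j}(X).
\end{equation}
The class $D\bullet_{\beta'}\alpha$ has degree $j+1-|\beta'|$. So \eqref{eq:QDE}
and the recursion for $g_k$ give
\begin{equation}\label{eq:comp}
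 \partial_D(\alpha,Y_\gamma)=(\theta+1-j)(D\bullet\alpha,Y_\gamma).
\end{equation}
Using the homogeneity of the quantum product, this becomes
\[
 \partial_DY_\gamma=(\theta+\mu-1)(D\bullet Y_\gamma)=D\bullet(\theta+\mu)Y_\gamma .
\]
For $D=c$ we get $(\theta+\mu)Y_\gamma=(1-c\,\bullet)^{-1}\mu Y_\gamma$. Hence
$Y_\gamma$ is a formal solution of \eqref{eq:sys}. The equation for $D=c$ has the
form $\theta Y=R(q)Y$, with $R$ convergent and $R(0)$ nilpotent. The usual majorant
argument then shows that $Y_\gamma$ converges when
$|q^\beta|<\varepsilon^{|\beta|}$ for all effective $\beta\ne0$.

By \eqref{eq:QDE} we have $\cJ_\beta c=(c+|\beta|)\cJ_\beta1$. Moreover
\[
 g_{|\beta|}-(c+|\beta|)g_{|\beta|-1}=g_{|\beta|-1}=c(c+1)\cdots(c+|\beta|).
\]
Therefore $(1-c,Y_\gamma)=\int_Z\iota^*\gamma\cup\Pi$, and every period is obtained
in this way. The linear form $(1-c,\cdot)$ vanishes on $H^4(X)$. So \eqref{eq:sys}
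has at least $2h+2+\dim H^4(X)=\dim H$ independent solutions. This proves
integrability and (2).

Finally, $D\bullet(1-c\,\bullet)^{-1}$ is symmetric and $\mu$ is skew. It follows
that $\partial_D(\mu Y_1,Y_2)=0$. The kernel of this skew form is $H^4(X)$.
\end{proof}

Consequently $\Pi$ continues along every path of $\bT^\circ$, and continuation along
a loop changes $\Pi$ into $g\Pi$ for some $g\in\GL(A)$.

\begin{defn}
The \emph{monodromy group} $\mathbf M\subset\GL(A)$ is the group of these elements
$g$. Its action on $A^*\simeq\mathcal S$ preserves $\Omega$.
\end{defn}

\subsection{The solution attached to a point}

For $\alpha$ of degree $j$, the number $(\pt,\cJ_\beta\alpha)$ vanishes unless
$|\beta|\geq j$. Define $Y_\circ$ by
\[
 (\alpha,Y_\circ)=\sum_{|\beta|\geq j}(|\beta|-j+1)!\,(\pt,\cJ_\beta\alpha)\,q^\beta .
\]
The computation above, with $(k+1)!$ in place of $g_k$, shows that $Y_\circ$ is a
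convergent solution of \eqref{eq:sys} and that $(1-c,Y_\circ)=\varpi$.

Let $U$ be the symmetric operator $c\,\bullet$ at $q=1$. Put
\begin{equation}\label{eq:sigma}
 s_a=\sum_{\beta\neq0}\sum_i\langle\pt\,\psi^a,\phi_i\rangle_{0,2,\beta}\,\phi^i,
 \qquad\sigma(t)=\pt+\sum_{a\geq0}s_a\,t^{a+1}.
\end{equation}
Put also $G_d=\sum_{|\beta|=d}G_\beta$ and $G(t)=\sum_dG_dt^d=(1,\sigma(t))$.

By \eqref{eq:QDE}, the series $S(\alpha)=\sum_\beta(\pt,\cJ_\beta\alpha)q^\beta$
satisfies $\partial_DS(\alpha)=S(D\bullet\alpha)$. On the curve
$q^\beta=t^{|\beta|}$ we have $S(\alpha)=t^j(\alpha,\sigma(t))$ for $\alpha$ of
degree $j$. It follows that $f(t)=t\sigma(t)$ is an entire solution of
\begin{equation}\label{eq:ODE}
 tf'=(tU+\mu-1)f .
\end{equation}
Its Laplace transform $I(\lambda)=\int_0^\infty e^{-\lambda t}f(t)\,dt$ satisfies
\begin{equation}\label{eq:Laplace}
 (\lambda-U)I'=-\mu I .
\end{equation}
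On the curve $q^\beta=\lambda^{-|\beta|}$ we have
$c\,\bullet=\lambda^{\mu-1}U\lambda^{-\mu}$. So the substitution $Y=\lambda^\mu I$
identifies \eqref{eq:Laplace} with the restriction of \eqref{eq:sys} to this curve,
and it turns $\Omega$ into $(\mu I_1,I_2)$. Termwise integration shows that
$\lambda^\mu I(\lambda)$ is the restriction of $Y_\circ$.

\section{Positivity of point descendants}\label{sec:pos}

Fix a Hermitian norm on $H$. The result of this section is the following.

\begin{thm}\label{thm:pos}
Let $X$ be a Fano fourfold. There exists $\varepsilon>0$ such that, for all large
real $t$,
\[
 G(t)\geq e^{\varepsilon t}\qquad\text{and}\qquad
 (\sigma(t),\sigma(t))\geq\varepsilon\|\sigma(t)\|^2 .
\]
\end{thm}

The proof is given in \S\ref{sub:proofpos}.

\subsection{Free curves and a polynomial model}

Let $M_d$ be the stack of two-pointed genus zero stable maps to $X$ of degree $d$.
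Its virtual dimension is $d+3$. We call a stable map \emph{free} if all its
non-contracted components are free. We use the following standard facts, see
\cite[II.3, II.5, II.7, IV.3 and V.2]{Kol}.
\begin{enumerate}
\item[(a)] The non-free rational curves of degree at most $d$ lie in a proper closed
subset $W\subset X$. A free rational curve has degree at least $2$.
\item[(b)] At a free stable map, $M_d$ is smooth of the expected dimension. The
stratum with $k$ nodes is smooth of codimension $k$, and each evaluation map is
smooth on this stratum.
\item[(c)] There is an integer $e$ such that two general points of $X$ are joined by
an irreducible free rational curve of degree $e$.
\item[(d)] Two distinct points lie on finitely many rational curves of degree $1$.
\end{enumerate}

\begin{notn}
Let $(x,y)$ be a very general point of $X\times X$. Put $M_d(x)=\ev_1^{-1}(x)$ and
$M_d(x,y)=M_d(x)\cap\ev_2^{-1}(y)$. Denote by $F_d(x)\subset M_d(x)$ and
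$F_d(x,y)\subset M_d(x,y)$ the closures of the loci of maps with irreducible domain.
\end{notn}

Every rational curve through $x$ or $y$ is free. By (b) and generic smoothness, the
free loci of $M_d(x)$ and $M_d(x,y)$ are smooth of the expected dimensions $d-1$ and
$d-5$, and each node imposes one condition there. In particular they are contained
in $F_d(x)$ and $F_d(x,y)$.

Choose $\nu$ such that $-\nu K_X$ embeds $X$ in $\PP^N$, and put $\delta=\nu d$. Lift
$x$ to $\tilde x\in\C^{N+1}$, and consider the vector polynomials
\[
 P(\zeta)=\tilde x\,\zeta^\delta+P_1\zeta^{\delta-1}+\dots+P_\delta .
\]
Give weight $k$ to $P_k$, and let $\bP_d$ be the corresponding weighted projective
stack. For a non-empty closed substack $R$ of pure dimension $r$, put
$\deg R=\int_Rc_1(\mathcal O(1))^r>0$.

For a stable map in $M_d(x)$, let $C_1$ be the component that contains the first
marked point $p_1$. We call \emph{branches} the connected components of the closure
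of the complement of $C_1$. By stability, each branch has positive degree.

\begin{lem}\label{lem:model}
There is a morphism $\pi:M_d(x)\to\bP_d$ with $\pi^*c_1(\mathcal O(1))=\psi_1$. It
is an embedding on the locus of maps with irreducible domain. Moreover:
\begin{enumerate}
\item the maps with reducible domain have an image of dimension less than $d-1$;
\item for $0\leq k\leq d$, the intersection of $\pi(M_d(x))$ with the coordinate
subspace $\Lambda_k=\{\zeta^{\nu k}\text{ divides }P\}$ has dimension at most
$d-k-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a nonzero tangent vector at $p_1$. The linear system $|p_1|$ then gives a
unique map $\zeta$ from the domain to $\PP^1$ which sends $p_1$ to $\infty$ with
derivative $1$, and $p_2$ to $0$. It is an isomorphism on $C_1$ and contracts the
branches.

Now apply Givental's morphism from the graph space to the space of polynomials
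\cite[\S11]{Giv96}. The result $P$ is the polynomial describing the map on $C_1$,
multiplied by $(\zeta-\zeta_i)^{\nu d_i}$ for each branch of degree $d_i$ attached
at $\zeta_i$. By stability $P\neq\tilde x\zeta^\delta$. The coefficient $P_k$ is
homogeneous of degree $k$ in the tangent vector. This gives $\pi$ and its first two
properties.

Let $d_1$ be the degree of $C_1$. Let $k'$ be the degree of the branch containing
$p_2$, with $k'=0$ if $p_2\in C_1$. Let $s=d-d_1-k'$ be the total degree of the
other branches. A branch of degree $1$ lies in $W$. Since $x\notin W$, it can be
attached to $C_1$ at finitely many points only. Hence
\begin{equation}\label{eq:half}
 \text{the positions of the other branches depend on at most $s/2$ parameters.}
\end{equation}
The parametrized map on $C_1$ depends on $d_1$ parameters, and we divide by $\C^*$.
So the image of this stratum has dimension at most $d_1+s/2-1=d-k'-1-s/2$. This
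proves (1) and (2).
\end{proof}

In particular $\psi_1$ is nef on $M_d(x)$. By symmetry there is a second morphism
$\pi'$ on $M_d(x,y)$, built from $p_2$, and $\psi_2$ is nef on $M_d(x,y)$.

The virtual class of $M_d(x)$ is $[F_d(x)]$ plus a cycle supported on maps with
reducible domain. By Lemma \ref{lem:model}(1), we get
\begin{equation}\label{eq:G}
 G_d=\int_{[M_d(x)]^{\vir}}\psi_1^{d-1}=\deg\pi(F_d(x))\qquad(d\geq1).
\end{equation}
The same argument in a fixed class shows that $G_\beta\geq0$. For $d\geq5$, put
\[
 K_d=\int_{F_d(x,y)}\psi_1^{d-5}=\deg\pi(F_d(x,y)).
\]
By generic flatness, this number does not depend on the very general pair $(x,y)$.

\subsection{Three inequalities}

Fix $e$ as in (c). Then $F_e(x,y)$ is not empty, so $e\geq5$ and $G_e>0$.

\begin{lem}\label{lem:glue}
For $d>e$ we have $G_d\geq(\nu d)^{-e}G_{d-e}$ and $K_d\geq(\nu d)^{4-e}G_{d-e}$.
\end{lem}

\begin{proof}
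We use a form of B\'ezout's theorem. Let $R\subset\bP_d$ have pure dimension $r$,
and let $R_i$ be the irreducible components of $R\cap\Lambda_e$. Then
\begin{equation}\label{eq:bezout}
 \sum_i\delta^{\dim R_i}\deg R_i\leq\delta^r\deg R .
\end{equation}
Indeed, we may assume that $R$ is irreducible and not contained in $\Lambda_e$. Some
coordinate vanishes on $\Lambda_e$ but not on $R$. Its divisor on $R$ contains
$R\cap\Lambda_e$ and has degree at most $\delta\deg R$. We conclude by induction on
$r$.

Take a general member of a component of $F_{d-e}(x)$, and let $y'$ be the image of
$p_2$. By (b), the pair $(y',y)$ is general in $X\times X$. Attach at $p_2$ a free
curve of degree $e$ joining $y'$ to $y$. The result is a free stable map, so it
belongs to $F_d(x,y)$. Therefore
\[
 \zeta^{\nu e}\cdot\pi(F_{d-e}(x))\ \subset\ \pi(F_d(x,y))\cap\Lambda_e
 \ \subset\ \pi(F_d(x))\cap\Lambda_e .
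\]
The left side has pure dimension $d-e-1$ and degree $G_{d-e}$. By Lemma
\ref{lem:model}(2), it is a union of irreducible components of both intersections.
Now \eqref{eq:bezout} shows that $\delta^{d-e-1}G_{d-e}$ is at most
$\delta^{d-5}K_d$ and at most $\delta^{d-1}G_d$.
\end{proof}

The stack $M_d(x,y)$ may have components of excess dimension. The next lemma shows
that they cannot make the invariants smaller. From now on, a correlator with index
$d$ is summed over all classes of degree $d$.

\begin{lem}\label{lem:eff}
For $a+b=d-5$ we have
$\langle\pt\,\psi^a,\pt\,\psi^b\rangle_d\geq\int_{F_d(x,y)}\psi_1^a\psi_2^b$.
\end{lem}

\begin{proof}
Write $[M_d(x,y)]^{\vir}=[F_d(x,y)]+\sum_Vm_V[V]$, where each $V$ is irreducible of
dimension $d-5$ and consists of maps with reducible domain. The number
$\int_V\psi_1^a\psi_2^b$ is non-negative. It vanishes unless $(\pi,\pi')$ is
generically finite on $V$. So it is enough to prove that $m_V>0$ when $(\pi,\pi')(V)$
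has dimension $d-5$.

Consider a general member of such a $V$. We call \emph{spine} the chain of components
joining $p_1$ to $p_2$, and we denote its degree by $d_0$. Its image under
$(\pi,\pi')$ is determined by the two end components of the spine, by the points
where the spine leaves them, and by the positions of the other branches on them. By
\eqref{eq:half}, these positions depend on at most $(d-d_0)/2$ parameters.

Suppose first that the spine is free. After stabilization it moves in a family of
dimension at most $d_0-5$. We must then have $d-5\leq d_0-5+(d-d_0)/2$, so $d_0=d$.
Thus the curve equals its spine. It is free and reducible, so $\dim V\leq d-6$, a
contradiction.

Hence the spine has a non-free component. Let $e_1$ be the degree of the part of the
spine before the first non-free component, and $e_2$ the degree of the part after
the last one. Both are positive since $x,y\notin W$, and $d_0\geq e_1+e_2+1$.

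By (b), the free chains of degree $e_1$ from $x$ to a point of $W$ form a family of
dimension at most $e_1-2$. The reducible ones form a family of dimension at most
$e_1-3$. The same holds at $y$. Therefore
\[
 d-5\ \leq\ e_1+e_2-4+\frac{d-d_0}2\ \leq\ d_0-5+\frac{d-d_0}2 .
\]
This forces $d=d_0=e_1+e_2+1$, and both chains are irreducible. So the curve is
$C_1\cup L\cup C_2$, where $L$ has degree $1$, and the pair $(C_1,C_2)$ moves in a
family of dimension $e_1+e_2-4$. The pairs whose images meet form a family of
dimension at most $e_1+e_2-6$. Hence the images of $C_1$ and $C_2$ are disjoint.

We claim that $V$ is an irreducible component of $M_d(x,y)$. If a deformation of
$C_1\cup L\cup C_2$ smooths a node, then each of its components passes through $x$
or $y$. It is therefore free, and such maps form a family of dimension at most
$d-5$. If both nodes persist, then $(C_1,C_2)$ determines the deformation up to
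finitely many choices. Indeed the nodes lie over $W$, and (d) applies to $L$. These
maps also form a family of dimension at most $d-5$. This proves the claim.

So $M_d(x,y)$ has the expected dimension at the generic point of $V$. Its virtual
class is its fundamental class there, and $m_V>0$.
\end{proof}

\begin{lem}\label{lem:prod}
For $a,b\geq0$ we have $(\pt,s_a)\geq K_{a+5}$ and
$(s_a,s_b)\geq K_{a+5}\,G_{b+1}$.
\end{lem}

\begin{proof}
The first inequality is Lemma \ref{lem:eff} with $b=0$. For the second, put
$d=a+b+6$. On the stack of two-pointed prestable curves of genus zero,
$\psi_1+\psi_2$ is the class of the divisor $\Delta$ of curves with a node
separating the marked points. The splitting axiom and Lemma \ref{lem:eff} give
\[
 (s_a,s_b)=\langle\pt\,\psi^{a+1},\pt\,\psi^b\rangle_d
 +\langle\pt\,\psi^a,\pt\,\psi^{b+1}\rangle_d
 \ \geq\ \int_{F_d(x,y)}\psi_1^a\psi_2^b\,\Delta .
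\]
On $F_d(x,y)$, the divisor $\Delta$ is effective. It contains all the maps with two
components, of degrees $a+5$ and $b+1$, through $x$ and $y$ respectively, because
these maps are free. Let $\Phi$ be the closure of their locus in
$F_{a+5}(x)\times_XF_{b+1}(y)$. Since $\psi_1$ and $\psi_2$ are nef, we get
$(s_a,s_b)\geq\int_\Phi\psi_1^a\psi_2^b$.

The class $\psi_2^b$ is pulled back from $F_{b+1}(y)$, where it is a class of top
degree with integral $G_{b+1}$. The fibre of $\Phi$ over a very general point of a
component of $F_{b+1}(y)$ is $F_{a+5}(x,y')$, and $(x,y')$ is a very general pair by
(b). Hence $\int_\Phi\psi_1^a\psi_2^b=K_{a+5}G_{b+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pos}}\label{sub:proofpos}

\noindent\textbf{Step 1.} \emph{Growth of $G$.}
By Lemma \ref{lem:glue} and induction, $G_{ke}\geq C^{-k}/(ke)!$. Hence
$G(t)\geq e^{\varepsilon t}$ for large $t$. On the other hand $G_d\leq C^d/d!$,
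because $\varpi$ converges. So there is a constant $C_0$ such that, for every $k$,
the sum $\sum_{d>C_0t}d^kG_dt^d$ tends to $0$. For large $t$ we deduce
\begin{equation}\label{eq:tail}
 \sum_{1\leq d\leq C_0t}G_dt^d\geq\frac12G(t),\qquad
 \sum_dd^kG_dt^d=O(t^kG(t)).
\end{equation}

\noindent\textbf{Step 2.} \emph{We have $(\sigma,\sigma)\geq\varepsilon G^2$.}
Put $K(t)=\sum_dK_dt^{d-4}$. By \eqref{eq:sigma} and Lemma \ref{lem:prod},
\[
 (\sigma,\sigma)\geq2K+K(G-1)\geq KG .
\]
By Lemma \ref{lem:glue} and \eqref{eq:tail},
\[
 K(t)\geq\sum_{1\leq d\leq C_0t}\Big(\frac t{\nu(d+e)}\Big)^{e-4}G_dt^d
 \geq\varepsilon G(t).
\]

\noindent\textbf{Step 3.} \emph{An orthogonal decomposition.}
Let $H_\R\subset H$ be the sum of the spaces of real classes of type $(j,j)$. Since
the virtual classes are algebraic, $H_\R$ contains $\sigma(t)$ and is stable under
the quantum product at $q=1$. Let $B\subset H_\R$ be the subalgebra generated by
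$H^2(X,\R)$ for this product. We claim that the Poincar\'e pairing is positive
definite on its orthogonal $B^\perp\subset H_\R$.

Let $r\in B^\perp$. It is orthogonal to $1$ and to $H^2(X)$, so $r=r_0+r_1+r_2$ with
$r_j$ of degree $j$. It is orthogonal to the classes $c\bullet D$, so $r_2$ is
primitive. By the Hodge--Riemann relations, $(r,r)=\int_Xr_2^2$ is positive unless
$r_2=0$. If $r_2=0$, then orthogonality to the classes $c\bullet c\bullet D$ gives
$r_1=0$, by the hard Lefschetz theorem. Orthogonality to $c^{\bullet4}$ then gives
$r_0=0$. This proves the claim.

In particular $H_\R=B\oplus B^\perp$. Let $\sigma_B$ be the component of $\sigma$ in
$B$. The claim gives
\begin{equation}\label{eq:HR}
 (\sigma,\sigma)\geq\varepsilon\|\sigma\|^2-C\|\sigma_B\|^2 .
\end{equation}

\noindent\textbf{Step 4.} \emph{Conclusion.}
Extend $S$ linearly over the functions of $q$, and give weight $|\beta|+j$ to
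$q^\beta H^{2j}(X)$. If $\alpha(q)$ has weight $k$, then
$S(\alpha)=t^k(\alpha(1),\sigma(t))$ on the curve $q^\beta=t^{|\beta|}$. Iterating
the differential equation of $S$, we get
\[
 \partial_{D_1}\cdots\partial_{D_k}S(1)
 =S\big(D_1\bullet\dots\bullet D_k+\text{terms of weight}<k\big).
\]
On the same curve, the left side equals
$\sum_\beta\prod_i(D_i\cdot\beta)\,G_\beta t^{|\beta|}$. We have $G_\beta\geq0$ and
$|D_i\cdot\beta|\leq C|\beta|$, so this is $O(t^kG(t))$ by \eqref{eq:tail}. Hence
\[
 (D_1\bullet\dots\bullet D_k,\sigma)=O(G+\|\sigma\|/t).
\]
The pairing is non-degenerate on $B$, so $\|\sigma_B\|=O(G+\|\sigma\|/t)$. For large
$t$, \eqref{eq:HR} now gives $(\sigma,\sigma)\geq\varepsilon\|\sigma\|^2-CG^2$.
Together with Step 2, this proves the theorem. \qed

\begin{rem}\label{rem:dim}
The hypothesis $\dim X=4$ is essential in Lemma \ref{lem:eff} and in Step 3. In
higher dimension the chains $C_1\cup L\cup C_2$ can have excess dimension, and we do
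not control the sign of their contribution.
\end{rem}

\section{The monodromy group}\label{sec:mono}

\begin{thm}\label{thm:main}
Let $Z$ be a smooth anticanonical divisor in a Fano fourfold. Then $\mathbf M$ is a
Zariski dense subgroup of $\Sp(A,\langle\cdot,\cdot\rangle)$.
\end{thm}

Denote by $\fg\subset\mathfrak{gl}(A)$ the Lie algebra of the Zariski closure of
$\mathbf M$. It contains the logarithm of the unipotent part of every element of
$\mathbf M$.

\subsection{The dominant singularity}

We use the following result. It is proved in \cite{PS} for monotone symplectic
manifolds with a smooth anticanonical divisor, and in \cite{Che} for all closed
monotone symplectic manifolds. Recall that symplectic and algebraic Gromov--Witten
invariants agree \cite{LT}.

\begin{thm}[Pomerleano--Seidel, Chen]\label{thm:exp}
Over $\C(\!(1/t)\!)$, the system \eqref{eq:ODE} is a direct sum, indexed by the
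eigenvalues $u$ of $U$, of regular singular systems twisted by $e^{ut}$. These
regular singular systems have rational exponents.
\end{thm}

We need two standard consequences.
\begin{enumerate}
\item[(i)] By the Hukuhara--Turrittin theorem, a solution of \eqref{eq:ODE} on
$\R_{>0}$ is a sum of solutions $e^{ut}f_u(t)$. Each nonzero $f_u$ has a nonzero
asymptotic expansion in the functions $t^a(\log t)^k$, with $a\in\Q$.
\item[(ii)] By the stationary phase formula \cite{Mal}, the Laplace transformed
system \eqref{eq:Laplace} has regular singularities with rational exponents at the
eigenvalues of $U$.
\end{enumerate}

\begin{lem}\label{lem:asym}
There exist $T>0$ and $v,I_0\in H$, with $Uv=Tv$ and $(v,v)\neq0$, such that $I$ is
holomorphic for $\operatorname{Re}\lambda>T$ and
\[
 I(T+\eta)=-v\log\eta+I_0+o(1)\qquad(\eta\to0^+).
\]
\end{lem}

\begin{proof}
Apply (i) to $f=t\sigma$ and keep the terms of largest size. We get
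\[
 f(t)=e^{Tt}t^a(\log t)^k\big(p(t)+o(1)\big),\qquad
 p(t)=\sum_{\operatorname{Re}u=T}e^{(u-T)t}v_u ,
\]
where the $v_u$ are not all zero. The equation gives $Uv_u=uv_u$. Since
$(1,f)=tG(t)$, Theorem \ref{thm:pos} shows that $T>0$. The same theorem gives
$(p,p)\geq\varepsilon\|p\|^2-o(1)$.

Take mean values in $t$. The mean of $\|p\|^2$ is $\sum\|v_u\|^2>0$. Eigenvectors of
$U$ with distinct eigenvalues are orthogonal, so the mean of $(p,p)$ is $(v_T,v_T)$.
Hence $v=v_T$ satisfies $(v,v)>0$.

The function $f_T=t^a\big(v(\log t)^k+v'(\log t)^{k-1}+\cdots\big)$ satisfies
\[
 tf_T'=\big(t(U-T)+\mu-1\big)f_T .
\]
Pair this equation with $v$ and use $(v,\mu v)=0$. The leading terms give $a=-1$.
Suppose that $k\geq1$. Then $Uv'=Tv'$, and the next terms give
$k(v,v)=(v,\mu v')$. But if we pair the equation with $v'$, the leading terms give
$(v',\mu v)=0$. This is a contradiction, so $k=0$.

We conclude that $f(t)=e^{Tt}t^{-1}\big(p(t)+O(t^{-\varepsilon})\big)$. In the
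Laplace integral over $[1,\infty)$, the term $u=T$ contributes $-v\log\eta$ plus a
function with a limit at $\eta=0$. The oscillating terms and the remainder also
have limits at $\eta=0$.
\end{proof}

\begin{prop}\label{prop:xi}
There exists $\xi\in\fg$ such that $\xi(\pt)$ has a nonzero component in $H^0(Z)$.
\end{prop}

\begin{proof}
Join a large real $\lambda$ to a point $T+\eta$ close to $T$, by a path in
$\operatorname{Re}\lambda>T$ that avoids the eigenvalues of $U$. Then go once around
$T$ and come back. Since $T\neq0$, the map $q^\beta=\lambda^{-|\beta|}$ sends this
loop into $\bT^\circ$. Let $2\pi i\,\xi\in\fg$ be the logarithm of the unipotent
part of its monodromy.

By (ii), $I(T+\eta)$ is a finite sum of terms $\eta^a(\log\eta)^k\varphi(\eta)$,
with $a\in\Q$ and $\varphi$ holomorphic. By Lemma \ref{lem:asym}, it equals
$-v\log\eta+I_0$ plus terms with $a>0$. On such expansions, $\xi$ acts as the
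derivative with respect to $\log\eta$. So it sends $I$ to a solution
$I_1=-v+O(\eta^\varepsilon)$.

The pairing $(\mu I_1,I)$ is constant and $(\mu v,v)=0$. Letting $\eta$ tend to $0$,
we find $(\mu I_1,I)=-(\mu v,I_0)$. On the other hand, pairing \eqref{eq:Laplace}
with $v$ gives $\eta\,(v,I')=(\mu v,I)$. In the limit this reads
$-(v,v)=(\mu v,I_0)$. Hence
\[
 (\mu I_1,I)=(v,v)\neq0 .
\]
Let $\varphi_0\in A^*$ be the projection to $H^0(Z)$. It corresponds to the period
$\varpi$, hence to the solution $I$. We have proved that
$\Omega(\varphi_0\circ\xi,\varphi_0)\neq0$.

For an integral class $D$, the loop $\rho\mapsto\rho+2\pi iD$ changes $\Pi$ into
$e^{2\pi iD}\Pi$. So $\fg$ contains the cup product $m_D$ by any $D\in H^2(Z)$. The
common kernel of the $m_D$ is $\C\,\pt$. Hence a linear form that vanishes on $\pt$
is a sum of forms $\varphi\circ m_D$. For these forms,
\[
 \Omega(\varphi\circ m_D,\varphi_0)=-\Omega(\varphi,\varphi_0\circ m_D)=0 .
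\]
Therefore $\varphi_0\circ\xi$ does not vanish on $\pt$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The grading of $A$ induces a grading of $\mathfrak{gl}(A)$, in degrees
$-3,\dots,3$. Let $\gr\fg$ be the span of the lowest homogeneous components of the
elements of $\fg$. It is a Lie subalgebra of the same dimension as $\fg$, and it
contains the operators $m_D$.

For $a\in A$, let $E_a$ be the endomorphism $b\mapsto\langle a,b\rangle a$. The part
of $\mathfrak{gl}(A)$ of degree $-3$ is the line spanned by $E_1$. By Proposition
\ref{prop:xi}, we have $E_1\in\gr\fg$. Conjugating by $\exp(m_D)$, we find that
$E_{e^D}\in\gr\fg$ for every $D$. Now
\[
 [E_a,E_{a'}](b)=\langle a,a'\rangle
 \big(\langle a',b\rangle a+\langle a,b\rangle a'\big),
\]
and $\langle e^D,e^{D'}\rangle=\frac16\int_Z(D'-D)^3$ is nonzero for general
$D,D'$. Identify $\mathfrak{sp}(A)$ with $\mathrm{Sym}^2A$. Then $\gr\fg$ contains
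the symmetric product of $e^D$ and $e^{D'}$ for general $D,D'$, hence for all
$D,D'$. The classes $e^D$ span $A$, so $\gr\fg\supset\mathfrak{sp}(A)$.

Thus $\dim\fg\geq\dim\Sp(2h+2,\C)$. By Proposition \ref{prop:sys}, $\mathbf M$
preserves the symplectic form $\Omega'$ on $A$ dual to $\Omega$. So $\mathbf M$ is
Zariski dense in the connected group $\Sp(A,\Omega')$.

It remains to compare the two forms. The relation $\langle\Pi,\theta\Pi\rangle=0$
persists under continuation. So $\langle\cdot,\cdot\rangle$ vanishes on the
$\Sp(A,\Omega')$-span of the nonzero decomposable bivector $\Pi\wedge\theta\Pi$. The
representation $\Lambda^2A$ is the sum of the irreducible hyperplane $\ker\Omega'$
and of a line. As $\dim A\geq4$, this line contains no nonzero decomposable
bivector. Hence the span contains $\ker\Omega'$, and the two forms are
proportional. \qed

\section{Applications}\label{sec:appl}

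\subsection{The ideal of quantum differential equations}

Let $\cD$ be the ring of differential operators on $\bT$ with rational
coefficients.

\begin{cor}\label{cor:ideal}
\begin{enumerate}
\item We have $\Ann_\cD(\Pi)=\Ann_\cD(\varpi)$, and $\cD/\Ann_\cD(\varpi)$ is a
simple module of rank $2h+2$.
\item Suppose that $\varpi(q)=\int_{\gamma_q}\omega_q$, where $\omega_q$ is a
relative closed form on an algebraic family over $\bT$ and $\gamma_q$ is a locally
constant cycle. Then, over a dense open subset of $\bT$, every component of $\Pi$
is the integral of $\omega_q$ over a locally constant cycle with complex
coefficients.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, $\mathbf M$ acts irreducibly on $A^*$. So the analytic
continuations of $\varpi$ span the space of periods. They satisfy the same algebraic
differential equations as $\varpi$, which gives the equality of the annihilators.
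The rank and the simplicity then follow from Proposition \ref{prop:sys}. In case (2),
the continuations of $\varpi$ are the integrals over the transports of $\gamma_q$.
\end{proof}

\begin{rem}
Mandel \cite{Man} proves that $\varpi$ is the classical period of a family of
Laurent polynomials when $X$ is part of a cluster Fano pair; see also \cite{Joh}.
For such a fourfold, Corollary \ref{cor:ideal} and \eqref{eq:mirror} show that the
periods of this family compute all the invariants $N_\beta$ of $Z$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:intro2}}\label{sub:GW}

For $g\in\Sp(A)$ close to the identity, the multiples of $g\Pi$ still form a
Lagrangian cone. So $g\Pi$ has locally the form \eqref{eq:mirror}, for a new
function $F^g$.

\begin{lem}\label{lem:transfer}
Any polynomial relation between $\tau$, $F$ and the partial derivatives of $F$ also
holds for $F^g$.
\end{lem}

\begin{proof}
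By \eqref{eq:mirror}, all these functions are universal rational expressions in a
jet $j^k\Pi$. After clearing denominators, the relation reads $\Psi(j^k\Pi)=0$ for a
polynomial $\Psi$. By continuation, $\Psi(g\,j^k\Pi)=0$ for all $g\in\mathbf M$. By
Theorem \ref{thm:main}, this holds for all $g\in\Sp(A)$.
\end{proof}

The subgroup $\GL(H^0\oplus H^2)$ of $\Sp(A)$ acts by linear substitutions on the
homogeneous function $w_0^2F(w/w_0)$. So the lemma applies to the functions
\begin{equation}\label{eq:subst}
 (w_0+\ell(\tau))^2\,F\Big(\frac{B\tau}{w_0+\ell(\tau)}\Big),
\end{equation}
where $\ell$ is a linear form, $B$ is a matrix, and $(w_0,\ell,B)$ is close to
$(1,0,\mathrm{id})$.

\smallskip
\noindent\emph{Proof of (1).} We first show that some $N_\beta$ is nonzero.
Otherwise $F$ is a nonzero cubic form, and all its fourth derivatives vanish. By
\eqref{eq:subst}, the function $F/(1+\ell)$ would be a polynomial for all small
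$\ell$. This is impossible.

Now suppose that a nonzero polynomial $P$ vanishes at all $\beta$ with
$N_\beta\neq0$. Put $Q(\beta)=(c\cdot\beta)^4P(\beta)$. Then $Q(\partial)F=0$. By
\eqref{eq:subst}, the function $F(B\tau)$ satisfies the same equation. Hence
$N_\beta\,Q({}^tB\beta)=0$ for all $\beta\neq0$ and all $B$ close to the identity.
The points ${}^tB\beta$ fill a neighbourhood of $\beta$. So every $N_\beta$
vanishes, a contradiction.

\smallskip
\noindent\emph{Proof of (2).} Suppose that only finitely many $n_\beta$ are nonzero.
Then the $N_\beta$ are supported on finitely many lines, and $h=1$ by (1). In this
case $F'''$ is a rational function of $e^\tau$. So there is a nonzero polynomial
relation between $F'''$ and $F''''$.

By (1), we can choose a point where both functions are nonzero. The substitutions
\eqref{eq:subst} with $\ell=0$ multiply their values by $B^3/w_0$ and $B^4/w_0^2$.
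The resulting pairs fill an open subset of $\C^2$. This contradicts Lemma
\ref{lem:transfer}.

\smallskip
\noindent\emph{Proof of (3).} Note that $2h^2+6h+3=h+\dim\Sp(A)$. A fundamental
matrix of \eqref{eq:sys} on $H/H^4(X)$ can be chosen with values in the symplectic
group of $\Omega$. Our field lies in the field generated by its entries over
$\C(\bT)$. This gives the upper bound.

For the lower bound, consider the map that sends $(g,q)$ to the $k$-jet of $F^g$,
with its base point, at the point defined by $g\Pi(q)$. By Lemma
\ref{lem:transfer}, its image lies in the Zariski closure of the set of $k$-jets of
$F$. So it is enough to show that its differential at a point $(\mathrm{id},q_0)$
near the large radius limit is injective for large $k$.

The kernels decrease with $k$. Let $(\xi,\dot q)$ belong to all of them. The first
order variation of $F$ under $\xi$ is a nonzero constant multiple of
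$\langle\xi\Pi,\Pi\rangle/\varpi^2$. It vanishes to infinite order at $q_0$, so
$\langle\xi\Pi,\Pi\rangle=0$. The elements of $\mathfrak{sp}(A)$ with this property
form a proper subspace, which is stable under $\mathbf M$. By Theorem
\ref{thm:main}, it is an ideal of the simple Lie algebra $\mathfrak{sp}(A)$. Hence
$\xi=0$. Finally $\dot q=0$, because the mirror map is a local isomorphism. \qed

\section{Examples: the quintic and a nef complete intersection}\label{sec:ex}

\subsection{The quintic in $\PP^4$}

Let $p$ be the hyperplane class and put $\partial=q\,d/dq$, so that $c=5p$ and
$\theta=5\partial$. With $y_j=(p^j,Y)$, the equations \eqref{eq:comp} are
\[
 \partial y_j=(5\partial+1-j)y_{j+1}\quad(0\leq j\leq3),\qquad
 \partial y_4=(5\partial-3)(qy_0).
\]
The period $y=y_0-5y_1$ satisfies $y_1=\partial y$ and $y_0=(5\partial+1)y$.
Eliminating the $y_j$, we find
\[
 \partial^4y=5q(5\partial+1)(5\partial+2)(5\partial+3)(5\partial+4)\,y .
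\]
This is the operator obtained in \cite{MM} by left cancellation from the GKZ
operator of order five. Here the cancellation is the passage to the quotient by
$H^4(X)$. In this case Theorem \ref{thm:main} recovers the density in $\Sp(4,\C)$
known from \cite{BH}.

\subsection{The complete intersection of bidegrees $(4,0)$ and $(0,3)$ in
$\PP^3\times\PP^2$}

This threefold is the product of a K3 surface and an elliptic curve. It has trivial
canonical bundle and is cut out by nef divisors in a Fano manifold. All its
invariants $N_\beta$ vanish, and its ambient quantum $\cD$-module is a tensor
product of modules of ranks three and two. So for complete intersections, ampleness
cannot simply be replaced by nefness in Theorems \ref{thm:intro1} and
\ref{thm:intro2}.

\end{document}
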